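# Finite-time blow-up for the defocusing nonlinear wave equation in three space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every sufficiently large odd $p$, the equation $\partial_t^2\phi-\Delta\phi+\phi^p=0$ on $\mathbb R^{1+3}$ has real, radial, smooth, compactly supported data whose solution blows up in finite time. The proof combines an explicit solution of the limit $p=\infty$, an analysis of thin layers near the light cone, and Schauder's theorem. It uses no computer assistance.

## 1. Introduction

Consider the defocusing wave equation
$$\partial_t^2\phi-\Delta\phi+\phi^p=0,\qquad \phi:\mathbb R^{1+d}\to\mathbb R,\qquad p\text{ odd}.\tag{1.1}$$
In the physical dimension $d=3$, smooth solutions are global for $p<5$ (Jörgens [9]) and for $p=5$ (Struwe [16], Grillakis [8]). Global regularity in the supercritical range is a long-standing question; see Bourgain [3]. For $d=3$ and $p>5$, solutions with bounded critical norm are global (Kenig–Merle [10], Killip–Visan [11]). The following blow-up results are known for smooth data.

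- Tao [18] treated $d=3$, $p>5$, for a system of 40 equations with a specially designed potential.
- Following the work of Merle–Raphaël–Rodnianski–Szeftel [12] on the Schrödinger equation, Shao–Wei–Zhang [14] and Buckmaster–Chen [4] treated the complex-valued equation for certain powers in dimensions $d\ge4$.
- For (1.1) itself, Cadiot–Ionescu–Palasek [6] gave a computer-assisted proof for $p=3,5,7$ in dimensions $d\ge9,7,6$ respectively. Shao–Wei–Zhang [15] treated all $d\ge4$ and all large odd $p$.

Dimension three was reached for the Schrödinger equation in [5], but it has remained open for the wave equation, even for complex solutions. The imploding fluid profiles used in [14, 15] do not exist when $d=3$; see [15, §1]. Neither do nonzero smooth self-similar solutions [18, Proposition 2.2].

**Theorem.** *There is $p_0$ such that for every odd $p\ge p_0$ there are real radial data $(\phi_0,\phi_1)\in C_c^\infty(\mathbb R^3)^2$ for which the smooth solution of (1.1) has a finite lifespan $T_*$. In particular, $\limsup_{t\uparrow T_*}\|\phi(t)\|_{L^\infty}=\infty$.*

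Adding dummy variables and cutting off gives blow-up for the same powers in every dimension $d\ge3$. This range of dimensions is optimal, since (1.1) is subcritical for $d\le2$. The proof is by contradiction and compactness. It gives neither a value of $p_0$ nor a blow-up rate, and it does not settle small powers such as $p=7$.

**The mechanism.** For large $p$, the function $2r\phi$ behaves like a string bouncing between the walls $\pm2r$. Each bounce lowers the slope of the incoming wave, so the limit problem has no growth. At finite $p$, however, a bounce has an inner structure of width about $r/p$. Two bounces off the same wall at slightly different radii leave a narrow dip in the slope. Later bounces disperse the dip into an oscillating wave whose crests overshoot the ambient slope.

The overshoot is only a tiny fraction of the ambient slope. We therefore make the ambient slope large by nesting $k$ copies of one profile at scales $1,\Lambda^{-1},\dots,\Lambda^{1-k}$ along the light cone, with $\Lambda\asymp p^{1/k}$. While the outermost copy reflects through the origin, it creates a new innermost copy. Assuming global regularity, we tune this process to obtain an exactly discretely self-similar solution, which is a contradiction.

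The limit $p\to\infty$ and its link with Liouville's equation were studied in one dimension by Tao [17]. An explicit formula for a string against one flat obstacle is due to Bamberger–Schatzman [1]; see also [7]. We express reflections through Pitman's transform [13], whose two-wall iteration appears in Bougerol–Defosseux [2]. We prove everything we need about these objects.

**Constants.** We fix in turn a large even integer $J$, a large integer $k$ and a small $\eta>0$. Then $p\to\infty$.

## 2. The characteristic problem

Put $u=t-r$, $v=t+r$, $\rho=v-u$, $R=2\pi$ and $\triangle=\{-R\le u\le v\le0\}$. For radial $\phi$ let
$$W=\rho\phi,\qquad \sigma=W_v,\qquad G=\tfrac14\rho\phi^p .$$
Equation (1.1) with $d=3$ becomes $W_{uv}=-G$. We prescribe the incoming slope on $u=-R$:
$$\partial_u\sigma=-G,\qquad \phi(u,v)=\int_0^1\sigma(u,u+y\rho)\,dy,\qquad \sigma(-R,\cdot)=\psi .\tag{2.1}$$
If we also allow $v<u$, this is an ODE in each space $C^n$ of functions of $v$. Hence $\psi\in C^\infty[-R,0]$ generates a unique local smooth solution in $\triangle$. It depends continuously on $\psi$ in $C^\infty$, and it continues in $u$ as long as $\phi$ is bounded. By the equation and induction, the odd Taylor coefficients of $\phi$ at $r=0$ vanish. So $\phi$ is smooth as a function on $\mathbb R^{1+3}$.

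The nonnegative quantities $E=\frac{2}{p+1}WG$ and $D=2\frac{p-1}{p+1}G\phi$ satisfy
$$\partial_u\sigma^2+\partial_vE+D=0,\qquad \partial_vW_u^2+\partial_uE-D=0 .\tag{2.2}$$
On the axis $E=0$ and $W_u=-\sigma$. The first identity gives $\|\sigma(u,\cdot)\|_{L^2}\le\|\psi\|_{L^2}$. If $|\psi|\le K$ and $|\phi(-R,\cdot)|\le1$, the two identities give, on all null segments and uniformly in $p$,
$$\int\sigma^2dv+\int (W_u^2+E)\,du+\iint|G|\le C(K).\tag{2.3}$$
In particular, $W$ is then bounded in $C^{1/2}$. We also record
$$\partial_vG=\tfrac p4\phi^{p-1}\big(\sigma-\tfrac{p-1}p\phi\big).\tag{2.4}$$

Call $p$ *regular* if all real radial $C_c^\infty(\mathbb R^3)$ data have global smooth solutions.

**Lemma 2.1.** *If $p$ is regular, every smooth $\psi$ generates a bounded smooth solution on $\triangle\setminus\{(0,0)\}$. Consequently*
$$(\mathcal R_\Lambda\psi)(v)=\Lambda^{-2/(p-1)}\sigma(-R/\Lambda,v/\Lambda)$$
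*depends continuously on $(\Lambda,\psi)\in(1,\infty)\times C^\infty[-R,0]$, and no $\mathcal R_\Lambda$ has a nonzero fixed point.*

*Proof.* Let the solution exist maximally for $u<u^*\le0$. Since $|\phi|\le C\rho^{-1/2}$, it can be unbounded only near $(u^*,u^*)$. For small $\varepsilon$, take its Cauchy data on the ball $\{t=u^*-\varepsilon,\ v\le\min(u^*+\varepsilon,0)\}$ and extend them to radial $C_c^\infty$ data. The resulting global solution agrees with $\phi$ near $(u^*,u^*)$, by finite speed of propagation. Hence $\phi$ is bounded and $u^*=0$.

If $\mathcal R_\Lambda\psi=\psi$, scaling and uniqueness give $\phi(u/\Lambda,v/\Lambda)=\Lambda^{2/(p-1)}\phi(u,v)$. Boundedness forces $\phi=0$. ∎

**From now on we suppose that infinitely many odd $p$ are regular**, and $p\to\infty$ along these values. We will contradict Lemma 2.1.

## 3. The limit $p\to\infty$

### 3.1. The reflection rule

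For a continuous path $A$, let $A^*$ be its running maximum. If $A$ starts at $0$ and $c\le0$, put
$$\mathcal P_cA=A-2(A^*+c)_+ .$$
This map is 3-Lipschitz in the supremum norm. Since $(\mathcal P_cA)^*=\min(A^*,-c)$, we have $\mathcal P_{c'}\mathcal P_c=\mathcal P_{\max(c,c')}$.

A *rectangle* is a set $[u',u'']\times[v',v'']\subset\triangle$ with $u''<v'$. Given a rectangle and a sign, put
$$\chi=\pm W-\rho,\qquad A(v)=\chi(u',v)-\chi(u',v'),\qquad B(u)=\chi(u,v'),\qquad X=\tfrac12(A+B-\chi).$$
The *reflection rule* with this sign is
$$X(u,v)=(A^*(v)+B^*(u))_+.\tag{3.1}$$
It says that $\chi(u,\cdot)-\chi(u,v')=\mathcal P_{B^*(u)}A$, and it is symmetric in $u$ and $v$.

The rule can be *glued*. Cut a rectangle into a grid. Suppose that on the $i$-th cell $\chi\le e_i$ and the rule holds with error at most $e_i$. Then it holds on the whole rectangle with error $C\sum e_i$, where $C$ is absolute. Indeed, along a row of cells we have $A_{i+1}=\mathcal P_{c_i}A_i+O(e_i)$ with $c_i\le0$. Any composition of the $\mathcal P_{c_i}$ is a single $\mathcal P_c$, so telescoping amplifies each error by at most 3. The rows are then glued in the same way.

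**Lemma 3.1.** *Suppose a solution satisfies (2.3), and that $\rho\ge c$ and $\pm\phi\ge-1+c$ on a rectangle, where $c>0$. Then (3.1) holds there with error at most*
$$C\big(A^*(v'')/\log p+\log^5p/p\big).$$

*Proof.* Take the sign $+$. Hölder continuity and $\int\phi^{p+1}du\le Cp$ give $\phi^{p+1}\le Cp^3$. Thus $\chi\le C\log p/p$.

First consider a cell of diameter at most $\log^{-2}p$. Let $\rho_*$ be a value of $\rho$ on it, and put $\lambda=p/\rho_*$ and $\tilde G=\frac14\rho_*e^{\lambda\chi}$. Distinguishing whether or not $\chi\ge-C'\log p/p$, with $C'$ large, we get
$$G=\tilde G\,(1+O(1/\log p))+O(p^{-10}).$$
Let $\tilde z=\frac12\int_{u'}^u\tilde G$ and $\tilde X=\int_{v'}^v\tilde z$. Since $\chi_v=A'-\int_{u'}^uG$,
$$\partial_v\tilde z=\lambda\int_{u'}^u\chi_v\,\partial_u\tilde z=\lambda\tilde z\,\big(A'-\tilde z+O(\tilde z/\log p+p^{-10})\big).$$
Put $e_*=\max\tilde X/\log p+p^{-10}$. One integration gives $\tilde z e^{\lambda\tilde X}=\tilde z(u,v')e^{\lambda A+O(\lambda e_*)}$. A second gives
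$$\tilde X=\frac1\lambda\log\Big(1+\frac p8\int_{u'}^ue^{\lambda B}\int_{v'}^ve^{\lambda A}\Big)+O(e_*).$$
The logarithmic term is $(A^*+B^*)_++O(\log p/p)$. The upper bound is clear. The lower bound follows from Hölder continuity if both intervals are longer than $p^{-2}$. Otherwise $A^*+B^*\le C\log p/p$.

So the rule holds on a cell with error $C(\max|X|/\log p+\log p/p)$. Glue $O(\log^4p)$ cells and use that $X=\frac12\iint G$ is additive. The total error is $C(|X(u'',v'')|/\log p+\log^5p/p)$. Applying this at $(u'',v'')$ bounds $|X(u'',v'')|$ by $2A^*(v'')+C\log^5p/p$. ∎

### 3.2. An explicit solution

Call a continuous $W$ on $\triangle$ *reflecting* if $|W|\le\rho$ and (3.1) holds with the sign $\pm$ on every rectangle where $\pm W>-\rho$.

Let $\operatorname{tri}$ be the 4-periodic triangle wave with $\operatorname{tri}(y)=y$ on $[-1,1]$. For $h\in C[-R,0]$ and $u<v$, let $\hat h=\hat h_{u,v}$ be the derivative of the least concave majorant on $[u,v]$ of a primitive of $h$. It is continuous and nonincreasing. Its supremum is the supremum of the means of $h$ over intervals $[u,y]$. Its infimum is the infimum of the means over intervals $[y,v]$. Define
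$$W_h(u,v)=\int_u^v\operatorname{tri}(\hat h_{u,v}),\qquad H_L(v)=\int_{-R}^v(h-L),\qquad M_L(u,v)=\max_{[u,v]}H_L .$$
We have $\int_u^v(\hat h-L)_+=M_L-H_L(u)$. Therefore, wherever $\hat h\ge-1$,
$$W_h=\int_u^vh-2\sum_{j\ge1}(-1)^{j-1}\big(M_{2j-1}(u,v)-H_{2j-1}(u)\big).\tag{3.2}$$
Adding a multiple of 4 to $h$ reduces the general case to this one. So $W_h$ is continuous in $(u,v,h)$.

A point with $|W_h|=\rho>0$ is a *contact*. At a contact, $\hat h$ is identically an odd integer $L$, called its *level*. Equivalently, $H_L(u)=H_L(v)=M_L(u,v)$.

**Lemma 3.2.** *$W_h$ is the unique reflecting function with its values on $u=-R$.*

*Proof. Existence.* By gluing, it suffices to check small rectangles. Near a point that is not a contact, each $M_L$ with $L$ odd is independent of one of its two variables. There $X=0$ and $A^*+B^*<0$.

Near a contact of level $L$ we have $|\hat h-L|\le2$. With the sign $\operatorname{tri}(L)$,
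$$\chi=-\int_u^v|\hat h-L|=H_L(u)+H_L(v)-2M_L(u,v).\tag{3.3}$$
Hence $\chi(u,\cdot)-\chi(u,v')=\mathcal P_{c(u)}(H_L-H_L(v'))$, where $c(u)=H_L(v')-M_L(u,v')$ is nondecreasing. Also $B(u)=c(u)+H_L(u)-M_L(u,v')\le c(u)$, and $c$ increases only where equality holds. Thus $c(u)=\max(c(u'),B^*(u))$, and the composition law gives (3.1).

*Uniqueness.* Suppose a reflecting $W$ equals $W_h$ for $u\le u^\circ<0$. For $v$ near $u^\circ$, formula (3.3), with $L$ the odd integer nearest $h(u^\circ)$, shows that $W_v(u^\circ,v)$ is close to $\operatorname{tri}(h(u^\circ))$. After a change of sign, it lies in $[-\frac12,\frac32]$ for $v\le u^\circ+\varepsilon$.

Both rules preserve this range of slopes. The upper rule can only replace a slope $\sigma\ge1$ by $2-\sigma$, and the lower rule changes nothing. Using small rectangles, we get $W\ge-\rho/2$ on the triangle $u^\circ\le u\le v\le u^\circ+\varepsilon$. So the upper rule holds on $[u^\circ,u]\times[v',v]$. As $v'\downarrow u$ we have $B^*(u)\to0$, and the rule determines $W(u,v)$. Thus $W=W_h$ on this triangle.

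The rest of a thin strip $u^\circ\le u\le u^\circ+\varepsilon'$ is covered by finitely many rectangles, on each of which both functions avoid the same wall. The rule gives equality on them in turn. ∎

**Corollary 3.3.** *Let $p\to\infty$ with $|\psi_p|\le K$, $|\phi_p(-R,\cdot)|\le1$ and $W_p(-R,\cdot)\to W_h(-R,\cdot)$. Then $W_p\to W_h$ uniformly on $\triangle$.*

*Proof.* By (2.3), the sequence is precompact and its limits satisfy $|W|\le\rho$. They are reflecting by Lemma 3.1. ∎

**Lemma 3.4.** *Let $g\ge-1$ be continuous and let $Y_0(v)=\int_{-R}^vg$. Obtain $Y_j$ from $Y_{j-1}$ by applying $\mathcal P_0$ to the path $(-1)^{j-1}Y-(v+R)$. Then*
$$Y_j(v)=\int_{-R}^v\operatorname{tri}_j(\hat g_{-R,v}),\qquad \operatorname{tri}_j(y)=y-2\sum_{n\le j}(-1)^{n-1}(y-2n+1)_+ .$$

*Proof.* Let $L=2j-1$. For $y\ge-1$ we have $(-1)^{j-1}\operatorname{tri}_{j-1}(y)-1\le(y-L)_+$, with equality for $y\ge L$. By induction, the path being reflected lies below the running maximum of $\int_{-R}^v(g-L)$, and touches it wherever that maximum is attained. Its own running maximum is therefore $\int_{-R}^v(\hat g-L)_+$. ∎

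## 4. The profiles

In this section and in Lemma 5.1, asymptotic notation refers to $J\to\infty$ and is uniform in all parameters.

Let $T=\log^2J$ and $a\in[T,1.1T]$. Let $\mathcal Q$ be the set of $q\in W^{4,\infty}(-R,0)$ with
$$q(-R)=q(0)=q'(0)=0,\qquad \|q^{(n)}\|_\infty\le T^{-3}\quad(0\le n\le4).$$
It is convex, and compact in $C^3$. Put $P_0(v)=2Je^{av}(\sin v+q(v))$, so that
$$P_0^{(n)}(v)=2Je^{av}\big(\operatorname{Im}[(a+\mathrm i)^ne^{\mathrm iv}]+O(a^{n-3})\big),\qquad n\le3.\tag{4.1}$$
Thus $P_0'$ has exactly two critical points. They are a local maximum $u_*=-\pi-(2+o(1))/a$ and a minimum $u_{**}=-(2+o(1))/a$.

Fix a smooth bump $\zeta$ supported in $[-1,-\frac12]$ with integral 1. For $0<\kappa\le T^{-2}$ and $|\tau|\le e^{-7T}$, set
$$u_1=u_*+\kappa,\qquad \ell=P_0'(u_1),\qquad \theta=P_0(u_1)+\ell|u_1|+\tau,$$
$$f=P_0'+\theta\zeta,\qquad P(v)=\int_{-R}^vf,\qquad h=1-\ell+f .$$
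Then $h(u_1)=1$ and $H_1(0)-H_1(u_1)=\tau$. The following facts are read off from (4.1).

1. $\ell=(2+o(1))Je^{-\pi a-2}\in[e^{-4T},e^{-3T}]$ and $P(0)=\theta=(\pi+o(1))\ell$.
2. $f$ increases on $[-R,u_*]$ from $f(-R)\in(0,e^{-6T}]$ to $(1+o(1))\ell$. It then decreases to $f(u_{**})\ge-J/2$, and finally increases to $f(0)=2J$.
3. $f\le\ell/2$ on $[-R,-4]$, and $P\le\ell/2$ on $[-R,u_{**}]$. Hence $P(v)\le\frac23\ell(v+R)$ everywhere.
4. $f''=-(1+o(1))a^2\ell$ within $O(T^{-2})$ of $u_*$. Hence there is a unique $u_0<u_1$ with $H_1(u_0)=H_1(u_1)$, and $\delta:=u_0/u_1-1\asymp\kappa$.

By fact 3, $\sup\hat h_{-R,v}\in[1-\ell,1-\ell/3]$. So **there is no contact on $u=-R$**.

For $2\le j\le J$, the function $H_{2j-1}$ first decreases and then increases. There is a unique $u_j<0$ with $H_{2j-1}(u_j)=H_{2j-1}(0)$. It lies in $[-2/\log J,0)$ and solves
$$e^{au_j}\,\frac{\sin u_j+q(u_j)}{u_j}=\frac{j-1+\ell/2}J .$$
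The points $u_0<u_1<\dots<u_J$ do not depend on $\tau$. Put
$$\mu_j=u_0/u_j,\qquad \nu_n=1/\mu_{J+1-n}\quad(1\le n<J),\qquad Q=J\big(a+\tfrac12q''(0)\big)|u_0| .$$
Then $Q=(1+o(1))\pi aJ$. Taking logarithms in the equation for $u_j$ gives
$$\nu_n\ge\frac n{2Q}\ \text{ for all }n,\qquad \nu_n=\frac{n+O(1+n^2/J)}Q\ \text{ for }n\le J/2.\tag{4.2}$$

## 5. The layer at the light cone

### 5.1. A dispersed dip reproduces the profile

Let
$$F=\prod_{j=2}^J\frac{\mu_j-\partial_\xi}{\mu_j+\partial_\xi}\,(1+\partial_\xi)^{-1}\frac{e^\xi}{(1+e^\xi)^2},$$
where the inverses act on bounded functions.

**Lemma 5.1.** *For large $J$ there are continuous functions $\xi_*<-2$, $b\ge1$, $\alpha\in[e^{-J},J^{-2}]$ and $\Theta=(2\pi+o(1))\sqrt{\pi aJ}$ of $(a,q,\kappa)$ such that*
$$-F(\xi_*+v/b)=\alpha\big[(e^{av}\sin(v+\Theta))'+O(J^{-1/7}e^{av})\big]\qquad(-R\le v\le0).$$
*The same error bound holds for three derivatives in $v$. Moreover, $|F(\xi_*+v/b)|\le CT\alpha e^{-aR}$ for $v\le-R$.*

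*Proof.* We have $F=\frac1{2\pi\mathrm i}\int_{\operatorname{Re}s=1/2}\hat F(s)e^{s\xi}ds$, where
$$\hat F(s)=\frac{\pi s}{(1+s)\sin\pi s}\,\Pi(s),\qquad \Pi(s)=\prod_n\frac{1-\nu_ns}{1+\nu_ns}.$$
Let $\mathcal L$ run vertically from $\frac12$ to the ray $\arg s=\arctan(1/a)$, and then along this ray. For $\xi\le0$, conjugation symmetry and a contour deformation give
$$-F=\operatorname{Im}\mathcal F,\qquad \mathcal F(\xi)=-\frac1\pi\int_{\mathcal L}\hat F(s)e^{s\xi}ds .$$
Write $s=\sqrt Q\,z$ and $V=\sqrt Q\log Q$.

*Small $s$.* On $\mathcal L$ we have $|\hat F|\le CT|\Pi|$ and
$$|\Pi|\le\exp\Big(-c\sum_n\min\big(\nu_n|s|,1/(\nu_n|s|)\big)\Big).$$
For $|s|\le Q^{1/4}$, the terms with $J/4\le n\le J/2$ contribute at least $Q^{2/3}$ to the sum. For $|s|\ge Q^{1/4}$, the terms with $Q^{4/5}\le n\le J/2$ contribute at least $cV/|z|$. So there is an absolute $c_0\in(0,\frac12)$ such that $|\hat F|\le e^{-3V}$ on $\mathcal L\cap\{|z|\le c_0\}$.

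*The main range.* Let $c_0/2\le|z|\le4$ and $1/(3T)\le\arg z\le\frac12$. The function $\lambda(w)=\log\frac{w-1}{w+1}$ satisfies $|\lambda'(w)|\le CT/(1+|w|^2)$ in this sector. For large $w$,
$$\lambda(w)=-\frac2w+O(|w|^{-3}),\qquad \int_0^w\lambda=\mathrm i\pi-2-2\log w+O(|w|^{-2}).$$
Let $n_1=\lfloor Q^{2/3}\rfloor$. By (4.2),
$$\sum_{n\le n_1}\lambda(\nu_ns)=\frac{\sqrt Q}z\int_0^{n_1z/\sqrt Q}\lambda+O(T^2Q^{1/6}),\qquad \sum_{n>n_1}\lambda(\nu_ns)=-\frac2s\sum_{n>n_1}\frac1{\nu_n}+O(Q^{1/6}).$$
Also $\sum_{n>n_1}\nu_n^{-1}=Q(\log(J/n_1)+O(1))$. Therefore $\hat F=e^\Psi$, where $\Psi$ is holomorphic, continuous in the parameters, and
$$\Psi=\sqrt Q\Big[\mathrm i\pi\Big(z+\frac1z\Big)-\frac{\Gamma+2\log z}z\Big]+O(Q^{1/5}).$$
Here $\Gamma=(1+o(1))\log Q$ is real and independent of $z$. By Cauchy's estimates, we may differentiate this expansion on our ray at the cost of powers of $T$ in the error.

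*The saddle.* Since $\Gamma/a\to0$, on the part $c_0\le|z|\le3$ of the ray we have
$$\operatorname{Im}\Psi'(s)=\pi(1-|z|^{-2})+o(1)$$
in $C^1$ as a function of $|z|$. This has a unique zero $s_*=(1+o(1))\sqrt Q$, which is simple. Put
$$\xi_*=-\Psi'(s_*)=-(1+o(1))\log Q,\qquad b=\operatorname{Im}s_*.$$
Then $s_*/b=a+\mathrm i$. As a function of $|z|$ on the ray, $\Psi+\xi_*s$ has a critical point at $s_*$, and its second derivative is $-(2+o(1))V|z|^{-3}$. Its critical value has real part $-(2+o(1))V$ and imaginary part $(2\pi+o(1))\sqrt Q$. The part $|z|\ge3$ of the integral is negligible because $|\Pi|\le1$. Laplace's method gives
$$\mathcal F(\xi_*)=-(1+o(1))\sqrt{Q/(\pi V)}\;e^{\Psi(s_*)+\xi_*s_*}.$$
We may therefore write $\mathcal F(\xi_*)=\alpha(a+\mathrm i)e^{\mathrm i\Theta}$ with $\alpha$ and $\Theta$ as stated.

The same estimates show that
$$\mathcal F(\xi_*+v/b)=\mathcal F(\xi_*)\int_{\mathcal L}e^{(a+\mathrm i)vs/s_*}\,d\mathfrak m(s),$$
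where the complex measure $\mathfrak m$ has mass 1 and variation $O(1)$, and
$$\int_{|s/s_*-1|>Q^{-1/5}}(1+|s|)^3\,d|\mathfrak m|\le\exp(-Q^{1/10}).$$
For $v\le0$ the exponential has modulus at most 1. Both claims follow, since $\exp(-Q^{1/10})\ll J^{-1}e^{-aR}$. ∎

### 5.2. The nonlinear layer

Fix a large even $J$. From now on
$$\kappa=x/k,\qquad x\in[1,e^{2J}],\qquad \bar m=2Jk-\ell .$$
On $(-\infty,\xi_*]$ define $\mathsf z_0=\bar m/(1+e^{-\xi})$ and $\mathsf m_1=\bar m-2\mathsf z_0$. For $1\le j\le J$ define
$$\mathsf z_j'=\frac{\mu_j}{\bar m}\,\mathsf z_j(\mathsf m_j-\mathsf z_j),\qquad \mathsf m_{j+1}=2\mathsf z_j-\mathsf m_j-2.\tag{5.1}$$
Here $\mathsf z_j$ is the solution bounded away from zero. In general, for $\inf m>0$, this solution of $z'=\mu z(m-z)$ is
$$\frac1{z(\xi)}=\mu\int_{-\infty}^\xi\exp\Big(-\mu\int_{y}^\xi m\Big)dy .$$
It depends smoothly on $(\mu,m)$ in $C^3_b$. Put $\mathsf F=\mathsf m_{J+1}-\bar m+2J$.

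Divide (5.1) by $\bar m$ and expand as $k\to\infty$. Let $y_0=\mathsf z_0/\bar m$, so that $y_0'=y_0(1-y_0)$. If $\mu_1$ were 1, we would have $\mathsf z_1/\bar m=1-y_0$. Since $\mu_1=1+\delta$,
$$\mathsf z_1/\bar m=1-y_0-\delta g_1+O_J(k^{-2}),\qquad g_1'+g_1=y_0(1-y_0).$$
Thus $\mathsf m_2=\bar m-2-2\bar m\delta g_1+O_J(1/k)$. At each later step, the map $m\mapsto2z-m$ fixes constants and has linearization $(\mu_j-\partial)/(\mu_j+\partial)$ at $m=1$. Therefore
$$\mathsf F=-2\bar m\delta F+O_J(1/k)\quad\text{in }C^3_b.$$
All $\mathsf m_j$ are at least $\bar m/2$. As $\xi\to-\infty$, both $\mathsf m_j$ and $\mathsf z_j$ tend to $\bar m-2j+2$ for $j\geq1$, and $\mathsf F\to0$.

Put $\bar\alpha=2\bar m\delta\alpha\asymp Jx\alpha$. Fix $k\ge3$ so large that Lemma 5.1 gives, with absolute constants,
$$\begin{aligned}\mathsf F(\xi_*+v/b)&=\bar\alpha\big[(e^{av}\sin(v+\Theta))'+O(J^{-1/7}e^{av})\big]&&(-R\le v\le0),\\ |\mathsf F(\xi_*+v/b)|&\le CT\bar\alpha e^{-aR}&&(v\le-R),\end{aligned}\tag{5.2}$$
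the first estimate again with three derivatives.

## 6. One step of the cascade

The parameters $(a,q,x,\tau)$ now range over a compact set. In this section constants may depend on $J$, $k$ and $\eta$, and $o(1)$ refers to $p\to\infty$.

### 6.1. Contacts near the light cone

Let
$$\bar u_0=-R,\qquad \bar u_j=\tfrac12(u_{j-1}+u_j)\quad(1\le j\le J),\qquad \bar u=\bar u_{J+1}=\tfrac12u_J,$$
and put $I_j=[\bar u_j,\bar u_{j+1}]$. Choose $\eta<|\bar u|/2$, uniformly in the parameters, so that $h>2J$ and $P\ge\ell$ on $[-2\eta,0]$. By facts 2 and 3, $P$ equals its running maximum there. Hence
$$\hat h_{u,v}\ge1-\ell\qquad\text{for }v\ge-2\eta.\tag{6.1}$$

Suppose $\tau=0$. Then $H_1$ decreases, increases up to $u_1$, decreases, and increases again, and $H_1(u_0)=H_1(u_1)=H_1(0)$. So, for small $\eta$, the contacts with $v\ge-\eta$ are exactly:

- the single point $(u_0,0)$, of level 1;
- for each $1\le j\le J$, a continuous curve $u=u_j(v)$ of level $2j-1$, with $u_j(0)=u_j$.

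We take $\eta$ so small that $u_j(v)$ stays in the interior of $I_j$. By (3.2),
$$\partial_vW_h(\bar u_j,v)=\operatorname{tri}_{j-1}(h(v))\qquad(1\le j\le J+1,\ v\ge-\eta).\tag{6.2}$$

### 6.2. Nested data

Set
$$\Lambda=(pb\bar m/|u_0|)^{1/k},\qquad \xi(v)=\xi_*+\Lambda^kv/b,\qquad \epsilon=(\log p)^{-1/2},$$
$$h_0=\partial_vW_h(-R,\cdot),\qquad h_i=h+2Ji\quad(1\le i<k).$$

**The $J$ reflections of Lemma 3.4 carry the primitive of $h_i$ to that of $h_{i-1}$.** For $i\ge2$, this holds because $h_i\ge2J$ and $\operatorname{tri}_J(y)=y-2J$ for $y\ge2J-1$. For $i=1$, it holds because $\hat h_{-R,v}+2J$ takes values in $[-1,2J+1]$, where $\operatorname{tri}_J=\operatorname{tri}$.

Reflections do not increase the modulus of the slope, so $|h_0|\le4J+1$. By facts 2 and 3 and (6.1), $h_0=h$ on $[-R,-4]\cup[-2\eta,0]$.

Call $\Lambda^{-i}[-R,0]$ the *$i$-th window*, and write $\psi_i(y)=\psi(\Lambda^{-i}y)$. Put
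$$D_0=[-R,1-R]\cup[-\eta,-R/\Lambda],\qquad D_i=[-R,-R/\Lambda]\quad(0<i<k-1),\qquad D_{k-1}=[-R,0],$$
$$w_i=(2-i/k)e^{-5T}\quad(i<k-1),\qquad w_{k-1}=\epsilon .$$
Let $N(\psi)$ be the least $N$ such that, for all $0\le i<k$,
$$\sup_{-R\le y\le0}\Big|\int_{-R}^y(\psi_i-h_i)\Big|\le N4^{-Ji}\epsilon,\qquad \sup_{D_i}|\psi_i-h_i|\le Nw_i.\tag{6.3}$$
The function $N$ is convex in $\psi$, and jointly continuous in $\psi$ and the parameters.

We need a smooth function with $N\le\frac12$. Take $h_i(\Lambda^iv)$, where $i$ is the index of the smallest window containing $v$, and extend it by a constant to $v>0$. Let $\Sigma$ be its smooth average over $[v,v+p^{-1+3/(4k)}]$. The averaging length is smaller than every window by a power of $p$. The jumps between windows are $f(-R)+o(1)\le2e^{-6T}$. Hence $N(\Sigma)\le\frac12$ for large $p$.

Let $\mathcal C=\{\psi\in C^\infty[-R,0]:\|\psi^{(n)}\|_\infty\le K_n\text{ for all }n\}$, where
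$$K_0=6^{J+2}\cdot4Jk,\qquad K_n=p^{n(1-1/(2k))}\quad(1\le n\le4).$$
The numbers $K_n$ with $n\ge5$ are chosen in Step 6 below, large enough that $\Sigma\in\mathcal C$ for all parameters. Call $\psi$ *admissible* if $\psi\in\mathcal C$ and $N(\psi)\le1$.

There is no contact on $u=-R$, so (6.3) gives $|\phi(-R,\cdot)|\le1$ for admissible data and large $p$. Let $e_p$ be the supremum of $\|W-W_h\|_\infty$ over all parameters and admissible data. By Corollary 3.3 and compactness, $e_p\to0$. We restrict $\tau$ to
$$|\tau|\le\tau_p:=\sqrt{e_p}+p^{-1/2}.$$

Finally, with $\varepsilon_0=1$ and $\varepsilon_j=(-1)^{j-1}$ for $j\ge1$, put
$$m_j(v)=\varepsilon_j\sigma(\bar u_j,v)-1,\qquad z_j(v)=\frac{\varepsilon_j}2\int_{I_j}G\,du,\qquad \mathcal E_\tau=z_0(0)-\mathsf z_0(\xi_*).$$
Then $m_1=m_0-2z_0$, and $m_{j+1}=2z_j-m_j-2$ for $j\ge1$.

**Proposition 6.1.** *Let $p\to\infty$, with convergent parameters and admissible data $\psi$. The following hold for large $p$.*

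*(a) If $\tau=\pm\tau_p$, then $\pm\mathcal E_\tau>0$.*

*(b) If $\mathcal E_\tau=0$, then $\psi^+=\mathcal R_\Lambda\psi$ belongs to $\mathcal C$. For $1\le i<k$,*
$$\sup_y\Big|\int_{-R}^y(\psi^+_{i-1}-h_{i-1})\Big|\le(3^J+o(1))4^{-Ji}\epsilon.\tag{6.4}$$
*Uniformly on $[-R,1-R]\cup[-\eta,0]$,*
$$\psi^+(v)=\psi(v/\Lambda)-2J+\mathsf F(\xi(v/\Lambda))+o(1).\tag{6.5}$$

*Proof.* The function $W$ converges to a $W_h$ with $\tau=0$, whose contacts are listed in §6.1.

**Step 1: a Riccati equation.** On $I_j\times[-\eta,0]$ we have $-1+c\le\varepsilon_j\phi\le1+o(1)$. Points where $\varepsilon_j\phi\ge1-p^{-1/2}$ lie within $o(1)$ of the contact set. At all other points $\phi^{p-1}=O(p^{-10})$. Put $\beta_0=1/|u_0|$, and $\beta_j(v)=1/(v-u_j(v))$ for $j\ge1$. By (2.4),
$$\partial_vG=p\beta_jG\,(\varepsilon_j\sigma-1)+\big(o(p|G|)+O(p^{-9})\big)(1+|\sigma|).$$
Integrate over $I_j$, using $G=-\partial_u\sigma$ and $\varepsilon_jG\ge-Cp^{-10}$. We get $z_j\ge-p^{-9}$ and
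$$p^{-1}z_j'=\beta_jz_j(m_j-z_j)+o(1)(|z_j|+p^{-5})(1+|m_j|+|z_j|).\tag{6.6}$$

**Step 2: upper bounds.** Suppose $|m_j|\le K$ on an interval, with $K\ge1$. Then $z_j'\le-cpz_j^2$ wherever $z_j\ge\frac32K$. So $z_j\le2K$ at any fixed distance from the left endpoint, and there $|m_{j+1}|\le6K$. Since $|m_0|\le4Jk$ on $[-\eta,0]$, we obtain
$$|\sigma|\le K_0/2,\qquad \int_{-R}^{\bar u}|G|\,du\le C\qquad\text{for }u\le\bar u,\ v\ge-3\eta/4.\tag{6.7}$$

**Step 3: the first bounce.** We have $m_0\ge J$ on $[-\eta,0]$, and $m_0=\bar m+o(1)$ where $pv$ is bounded.

Suppose $z_0(0)\le\bar m/2$, and solve (6.6) backwards from $v=0$. Within a distance $O(1/p)$, $z_0$ falls below $\frac12$. Further left, $z_0'\ge cpz_0-p^{-4}$. Thus
$$|z_0(v)|\le Ce^{cpv}+p^{-4},\qquad \int_{-\eta}^0|z_0|=O(1/p).\tag{6.8}$$

If $\tau=\tau_p$, then (3.2) gives $X=\tau_p$ for $W_h$ on $I_0\times[-\eta,0]$. Indeed, the only contributing term is $M_1(\bar u_1,v)=\max(H_1(u_1),H_1(v))$. Hence $\int z_0\ge\tau_p-2e_p\gg1/p$, which forces $z_0(0)>\bar m/2$.

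If $\tau=-\tau_p$, then (3.3) gives $W_h-\rho\le-\tau_p$ on $I_0\times\{0\}$. Hence $z_0(0)\to0$. Since $c\le\mathsf z_0(\xi_*)<\bar m/2$, this proves (a).

Now assume $\mathcal E_\tau=0$. Then (6.8) holds. Also $z_0=\mathsf z_0(\xi(v))+o(1)$ on $[-\eta,0]$, because $\xi'=p\beta_0\bar m$.

**Step 4: the other bounces.** Fix $\frac34\eta=\eta_1>\dots>\eta_{J+1}=\frac12\eta$, and put
$$\mathcal G_j=[-\eta_j,(1-R)/\Lambda]\cup[-2\eta_j/\Lambda,0].$$
We prove two statements by induction on $1\le j\le J+1$.

- **(I$_j$)** On $\mathcal G_j$ we have $m_j=\psi-1-\bar m+\mathsf m_j(\xi(v))+o(1)$.
- **(II$_j$)** For $1\le i<k$, the path $\int_{-R}^y\sigma(\bar u_j,\Lambda^{-i}\cdot)$ is within $(3^{j-1}+o(1))4^{-Ji}\epsilon$ of the path $Y_{j-1}$ of Lemma 3.4 for $g=h_i$.

Step 3 gives the case $j=1$. Assume both statements for some $j\le J$. Then $m_j\ge\frac12$ on $\mathcal G_j$. Indeed, $m_j=\mathsf m_j+o(1)$ where $pv$ is bounded, and $m_j=\psi-2j+1+o(1)$ where $pv\to-\infty$.

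Suppose $z_j\ge\frac12$ at some point of $\mathcal G_j$. By (6.6), $z_j\ge\frac14$ to the right of this point within its component, and there $y=1/z_j$ solves
$$p^{-1}y'=\beta_j\big(1-(m_j+o(1))y\big).$$
This linear equation forgets its initial value exponentially on the scale $1/p$. On that scale $\beta_j$ and $\psi$ are constant up to $o(1)$, because $K_1=o(p)$. Comparing with (5.1), we find, at distance $\gg1/p$ from the starting point,
$$z_j=\psi-1-\bar m+\mathsf z_j(\xi(v))+o(1).\tag{6.9}$$

By (6.2), the mean of $z_j$ over the left half of $[-\eta_j,-\eta_{j+1}]$ tends to the mean of $h-2j+1$, which exceeds 1. So there is a starting point there, and (6.9) holds on the first component of $\mathcal G_{j+1}$.

In particular, $z_j\ge\frac14$ at the left edge of the first window. On the product of $I_j$ with that window, we therefore have $B^*(\bar u_{j+1})=O(\log p/p)$. By Lemma 3.1, the rescaled path is transformed by $\mathcal P_0$, with error $O(1/\log p)=o(\epsilon)$. This gives (II$_{j+1}$) for $i=1$.

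By Lemma 3.4 and (6.1), the mean of $z_j(\cdot/\Lambda)$ over the left half of $[-2\eta_j,-2\eta_{j+1}]$ now tends to the mean of $h_1-2j+1$, which again exceeds 1. So (6.9) holds on the second component of $\mathcal G_{j+1}$ too. This proves (I$_{j+1}$). That component contains the left edges of all the smaller windows, so Lemma 3.1 gives (II$_{j+1}$) for them as well.

**Step 5: no further bounce reaches the first window.** Put $v_*=-R/\Lambda$ and $\gamma=\ell/8$. By (I$_{J+1}$),
$$|\sigma(\bar u,v)|\le1-4\gamma\qquad\text{on }[-\eta/2,v_*].$$
On this interval let $Z(v)=\int_{\bar u}^v|G|\,du$ and $\bar E(v)=\int_{\bar u}^vE\,du\le CZ/p$. We have
$$\sigma(\bar u,v)^2-\sigma(v,v)^2\le2(1-4\gamma)Z,\qquad \int_{\bar u}^vD\,du\ge2(1-2\gamma)Z-o(1).$$
So (2.2) gives $\bar E'+4\gamma Z\le o(1)$. By (2.3), $\bar E=o(1)$ somewhere in $[-\eta/2,-3\eta/8]$. Integrating from that point, we find that $Z=o(1)$ somewhere in $[-\eta/2,-\eta/4]$.

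As long as $Z(v)\le\gamma$, we have $|\sigma|\le1-3\gamma$ on $[\bar u,v]\times\{v\}$. Then (2.4) shows that $\partial_v|G|<0$ wherever $|\phi|\ge1-2\gamma$. Hence $Z'\le Cp(1-2\gamma)^{p-1}$. By continuity, $Z=o(1)$ and $|\sigma|\le1-3\gamma$ for all $v\in[-\eta/4,v_*]$ and $u\in[\bar u,v]$.

For $v\ge v_*$, statements (I$_{J+1}$) and (II$_{J+1}$), with the absence of contacts on $u=-R$, give
$$\Big|\int_{v_*}^v\sigma(\bar u,\cdot)\Big|\le(1-c)(v-v_*).$$
On $[\bar u,-\eta/4]\times[-\eta/8,0]$ there is no contact, so $|\phi|\le1-c$ there. For $u\in[-\eta/4,v_*]$, write $W=\int_u^v\sigma$ and split the integral at $v_*$. While $|\phi|\le1-c'$, the slope changes by an exponentially small amount. A continuity argument in $u$ therefore gives, for some $c'>0$,
$$|\phi|\le1-c'\qquad\text{for }\bar u\le u\le v_*,\ v\ge\max(u,-\eta/8).\tag{6.10}$$
Thus $\sigma(v_*,\cdot)-\sigma(\bar u,\cdot)$ is exponentially small on $[v_*,0]$. Since $\Lambda^{-2/(p-1)}=1+O(\log p/p)$, we obtain (6.4), (6.5) and $|\psi^+|\le K_0$.

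**Step 6: derivatives.** Let $\mathcal D_n=\triangle\cap\{u\le v_*,\ v\ge-(1+2^{-n})\eta/16\}$. On $\mathcal D_0$ we have $|\sigma|\le K_0$ and $|\phi|\le2$. At a point of $\mathcal D_n$, either $\rho\ge c_n$ or $\{u\}\times[u,v]\subset\mathcal D_{n-1}$. We use the averaging formula in (2.1) and the identity
$$\rho\,\partial_v^n\phi=\partial_v^{n-1}\sigma-n\,\partial_v^{n-1}\phi .$$
They bound $\rho\,\partial_v^n\phi$ and $\partial_v^l\phi$, $l<n$, on $\mathcal D_n$ by the derivatives of $\sigma$ of order less than $n$ on $\mathcal D_{n-1}$. The same is then true of $\partial_v^nG$. By induction,
$$\sup_{\mathcal D_n}|\partial_v^n\sigma|\le K_n+C_n(p,K_0,\dots,K_{n-1}).$$
For $n\ge5$, choose $K_n\ge C_n$ successively. Since $\Lambda\ge2$, this gives $\|(\psi^+)^{(n)}\|_\infty\le K_n$.

For $n\le4$, the same induction gives $|\partial_v^n\sigma|\le Cp^n$. Indeed, for $u\le\bar u$ we have $|\partial_v^l\phi|\le Cp^{l-1}$ for $1\le l\le n$. Hence
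$$|\partial_v^nG|\le Cp^n|\phi|^{p-n}\le Cp^n(1+|G|),$$
and (6.7) applies. For $u\ge\bar u$, $\partial_v^nG$ is exponentially small by (6.10). Therefore $\|(\psi^+)^{(n)}\|_\infty\le C(p/\Lambda)^n\le K_n$. ∎

## 7. Proof of the theorem

Introduce one more parameter $\vartheta\in[-1,1]$, and let
$$\Omega=[T,1.1T]\times\mathcal Q\times[1,e^{2J}]\times[-1,1]\times[-\tau_p,\tau_p]\ \ni\ (a,q,x,\vartheta,\tau).$$
The set $\Omega\times\mathcal C$ is convex and compact in $\mathbb R^4\times L^2\times L^2$. On $\mathcal Q$ and $\mathcal C$, the $L^2$ topology coincides with the $C^3$ and $C^\infty$ topologies respectively.

**The map.** Given a point of $\Omega$ and $\psi\in\mathcal C$, put
$$\tilde\psi=\Sigma+\frac{\psi-\Sigma}{\max(1,2N(\psi)-1)},\qquad \psi^+=\mathcal R_\Lambda\tilde\psi .$$
By convexity, $\tilde\psi$ is admissible. It equals $\psi$ if $N(\psi)\le1$. Define the new innermost profile and its shape by
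$$g=\psi^+_{k-1}-2J(k-1)-1+\ell,\qquad q^+(v)=\frac{e^{-av}}{2J}\int_{-R}^v(g-\theta\zeta)-\sin v .$$
Let $\mathcal E_\tau$ be computed from $\tilde\psi$, and put
$$\mathcal E_a=\Theta-\vartheta-2\pi\big\lfloor\sqrt{1.05\,\pi TJ}\big\rfloor,\qquad \mathcal E_\vartheta=\int_{-R}^0g-\frac{\theta g(0)}{2J},\qquad \mathcal E_x=g(0)-2J .$$
Our map sends each scalar parameter $y$ to the point of its interval nearest to $y-\mathcal E_y$. It sends $q$ and $\psi$ to the $L^2$-nearest points to $q^+$ in $\mathcal Q$ and to $\psi^+$ in $\mathcal C$.

The map is continuous by Lemma 2.1, so Schauder's theorem gives a fixed point for each large regular $p$. Pass to a subsequence along which the parameters converge. At a fixed point, $\mathcal E_y>0$ forces $y$ to be the left endpoint of its interval, and $\mathcal E_y<0$ forces it to be the right endpoint.

**The defects vanish.** Proposition 6.1(a) gives $\mathcal E_\tau=0$. By part (b), $\psi^+\in\mathcal C$, so $\psi=\psi^+$.

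By Lemma 5.1, $\mathcal E_a<0$ when $a=T$ and $\mathcal E_a>0$ when $a=1.1T$. Hence $\mathcal E_a=0$, and $\Theta\equiv\vartheta\pmod{2\pi}$.

By (6.5) and (6.3), $g(v)=\mathsf F(\xi_*+v/b)+o(1)$ uniformly on $[-R,0]$. By Step 6, $g$ is bounded in $C^4$, so this also holds in $C^3$. For large $p$, the function $g$ therefore satisfies the first estimate in (5.2), with three derivatives. In particular,
$$\mathcal E_\vartheta=\bar\alpha\big(\sin\vartheta+O(J^{-1/7})\big).$$
At $\vartheta=\pm1$ this has the sign of $\vartheta$. Hence $\mathcal E_\vartheta=0$ and $\vartheta=O(J^{-1/7})$. Consequently, with three derivatives,
$$g=\bar\alpha\big[(e^{av}\sin v)'+O(J^{-1/8}e^{av})\big].\tag{7.1}$$

Recall that $\bar\alpha\asymp Jx\alpha$ and $e^{-J}\le\alpha\le J^{-2}$. So $g(0)<2J$ if $x=1$, and $g(0)>2J$ if $x=e^{2J}$. Hence $\mathcal E_x=0$ and $\bar\alpha=2J(1+O(J^{-1/8}))$.

**The profile is reproduced exactly.** The equations $\mathcal E_\vartheta=\mathcal E_x=0$ give $q^+(0)=(q^+)'(0)=0$. Also $q^+(-R)=0$ by definition. By (7.1) and $\theta=O(e^{-3T})$,
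$$\|q^+\|_{C^4}=O(T^4J^{-1/8})\le T^{-3}.$$
Thus $q^+\in\mathcal Q$, so $q=q^+$. This means that $g=f$, that is, $\psi^+_{k-1}=h_{k-1}$.

**The data are admissible.** We check that $N(\psi^+)\le1$. The innermost window has no error. For the other windows, the integral conditions in (6.3) follow from (6.4).

Let $i\le k-2$ and $y\in D_i\subset D_{i+1}$. Then $h_i(y)=h_{i+1}(y)-2J$, and (6.5) gives
$$|\psi_i^+(y)-h_i(y)|\le w_{i+1}+\big|\mathsf F(\xi_*+\Lambda^{k-1-i}y/b)\big|+o(1).$$
Here $y\le-R/\Lambda$. If $i\le k-3$, the middle term tends to zero. If $i=k-2$, then (5.2) bounds it by $CTJe^{-aR}\le e^{-6T}$, and $w_{k-1}\to0$. In both cases the right side is less than $w_i$ for large $p$.

Hence $N(\psi)\le1$ and $\tilde\psi=\psi$. We have found a smooth $\psi$ with
$$\mathcal R_\Lambda\psi=\psi,\qquad \psi(0)=2Jk+1-\ell\ne0 .$$
This contradicts Lemma 2.1. Therefore only finitely many odd $p$ are regular. The statement about the $L^\infty$ norm is the standard continuation criterion. ∎
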